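\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{The Order of the Hardy--Littlewood Majorant Constant\\
for $8/3\le p\le 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B_p(N)$ be the largest factor by which the $L^p$ norm of an idempotent
polynomial with frequencies in $\{1,\dots,N\}$ can grow when its coefficients
are replaced by numbers of modulus at most one. For $2<p<4$, Green and Ruzsa
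obtained $B_p(N)\lesssim N^{(p-2)(4-p)/(2p^2)}$ by interpolation between even
exponents. We show that this exponent is too large for every $2<p<3$, and that
for $8/3\le p\le3$ the true order is $N^{(p-2)/(2p^2)}$. The same results hold
for entrywise majorization of $N\times N$ matrices in the Schatten classes.

The upper bound comes from a majorant principle with a change of exponent: if
$|\widehat f|\le\widehat g$ and $8/3\le p\le3$, then
$\int|f|^{2p-2}\le g(0)^{p-2}\int|g|^p$. Both the exponent $2p-2$ and the
constant $1$ are optimal. The lower bound comes from a random compression of a
cone over a finite field. For $2<p<8/3$ our upper and lower exponents do not
meet.
\end{abstract}

\section{Introduction}\label{sec:intro}

We use the notation $e(x)=e^{2\pi ix}$, and $\|\cdot\|_p$ is the $L^p$ norm on
the circle $\T=\R/\Z$ of total mass one. Given trigonometric polynomials
\[
  f(x)=\sum_n a_ne(nx),\qquad g(x)=\sum_n b_ne(nx),
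\]
we write $f\prec g$ if $|a_n|\le b_n$ for all $n$. For a finite nonempty set
$\Lambda\subset\Z$, let $g_\Lambda(x)=\sum_{n\in\Lambda}e(nx)$, and put
\[
  B_p(\Lambda):=\sup_{f\prec g_\Lambda}\frac{\|f\|_p}{\|g_\Lambda\|_p},
  \qquad
  B_p(N):=\max_{\Lambda\subset\{1,\dots,N\}}B_p(\Lambda).
\]

Hardy and Littlewood~\cite{HL} observed that $B_p(N)=1$ when $p$ is an even
integer. For every other $p>2$ the constant eventually exceeds $1$~\cite{Boas},
and in fact tends to infinity~\cite{Bach}. Three frequencies already suffice to
make it exceed $1$. Mockenhaupt's conjecture that $\{0,1,k+2\}$ does so for all
$2k<p<2k+2$ was verified for small $k$ by Krenedits (see~\cite{Kren}), and in
general by Pan, You, Wang, Zhou, Zhang and Chen~\cite{Pan}.

Behind these examples lies the question of how large the failure can be.
Mockenhaupt~\cite{Mock} showed that a bound $B_p(N)\lesssim_\varepsilon
N^\varepsilon$ would imply the restriction and Kakeya conjectures, and asked for
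the least admissible power of $N$. The range relevant to restriction is
$2<p<4$. Green and Ruzsa~\cite{GR} for $p=3$, and Mockenhaupt and
Schlag~\cite{MS} for all non-even $p>2$, proved that $B_p(N)\gtrsim N^\eta$ for
some small $\eta>0$. Their examples are products of dilates of one fixed
counterexample. In the other direction, refining an argument of~\cite{Mock},
Green and Ruzsa interpolated between $L^2$ and $L^4$ to obtain
\begin{equation}\label{eq:GR}
  B_p(N)\lesssim N^{(p-2)(4-p)/(2p^2)}\qquad(2<p<4).
\end{equation}
We know of no earlier improvement of~\eqref{eq:GR} for any $p$.

The problem has a counterpart for matrices. Write $F\prec G$ if
$|F_{ij}|\le G_{ij}$ for all $i,j$. Let $\|F\|_{S_p}$ be the $\ell^p$ norm of
the singular values of $F$, and let $\|F\|$ be the operator norm. Define
\[
  M_p(N):=\sup\left\{\frac{\|F\|_{S_p}}{\|G\|_{S_p}}:
  F\prec G,\ G\ne0\text{ of size }N\times N\right\}.
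\]
Again $M_p(N)=1$ for even $p$, while Peller~\cite{Pel} and Simon~\cite{Sim}
showed that this fails for the other exponents. Our main result determines both
constants on an interval.

\begin{theorem}\label{thm:main}
For $8/3\le p\le3$,
\[
  B_p(N)\asymp M_p(N)\asymp N^{(p-2)/(2p^2)} .
\]
\end{theorem}

At $p=8/3$, for instance, the exponent is $3/64$, where~\eqref{eq:GR} gives
$1/16$. The upper bound rests on the following inequality, which replaces the
majorant property at these exponents.

\begin{theorem}\label{thm:ineq}
Let $8/3\le p\le3$. If $f\prec g$ and $F\prec G$, then
\[
  \int_\T|f|^{2p-2}\le g(0)^{p-2}\int_\T|g|^p,
  \qquad
  \|F\|_{S_{2p-2}}^{2p-2}\le\|G\|^{p-2}\,\|G\|_{S_p}^p .
\]
If $p\le r<2p-2$, there is no constant $C$ such that
$\|f\|_r^r\le Cg(0)^{r-p}\|g\|_p^p$ for all $f\prec g$, and none such that
$\|F\|_{S_r}^r\le C\|G\|^{r-p}\|G\|_{S_p}^p$ for all $F\prec G$.
\end{theorem}

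Equality holds for $f=g=1$. The majorant property at the exponent $4$ gives
these inequalities with $r=4$, and $2p-2<4$ as soon as $p<3$. On $\R^d$ the
theorem becomes a Fourier extension estimate.

\begin{corollary}\label{cor:measure}
Let $8/3\le p\le3$, and let $\mu$ be a finite positive measure on $\R^d$ with
$\widehat\mu\in L^p(\R^d)$. Then $\widehat{a\mu}\in L^{2p-2}(\R^d)$ for every
$a\in L^\infty(\mu)$. Moreover, there is a compactly supported measure of this
kind for which the conclusion fails in $L^r(\R^d)$ for every $r<2p-2$.
\end{corollary}

The number $2p-2$ is the Stein--Tomas exponent for a measure satisfying
$\mu(B(\xi,\delta))\lesssim\delta^{2d/p}$ and
$|\widehat\mu(x)|\lesssim|x|^{-d/p}$; see~\cite{Mock2,BS}. For bounded
densities, the corollary reaches this exponent from integrability alone, with
no ball condition and no pointwise decay. Extension theorems based on $L^p$
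averages of $\widehat\mu$ appear in~\cite{CFO,FR}. They concern
$a\in L^2(\mu)$, and in the present critical case they lead to the exponent
$2p$.

Below $8/3$ we improve~\eqref{eq:GR}, but we do not determine the order.

\begin{theorem}\label{thm:below}
For $2<p<8/3$, both $B_p(N)$ and $M_p(N)$ lie between constant multiples of
\[
  N^{(p-2)/(2p^2)}\qquad\text{and}\qquad N^{(p-2)(4-p)/(2p(7p-p^2-8))} .
\]
\end{theorem}

Since $7p-p^2-8>p$ for $2<p<4$, Theorems~\ref{thm:main} and~\ref{thm:below}
show that the exponent in~\eqref{eq:GR} is not sharp for any $2<p<3$. Whether
the lower bound gives the true order for $2<p<8/3$ is left open.

\medskip
\textbf{Proof strategy.} Normalize $g(0)=1$, and let $S=\{|f|>h\}$. The
Hal\'asz--Montgomery inequality \cite[Chapter~7]{Mont} says that
$|g(x-y)|\ge h^2$ on average over $x,y\in S$. The set where $|g|\gtrsim h^2$
is small, because $g\in L^p$. Hence $S$ can be large only if its differences
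are concentrated. To exclude this we use the majorization a second time. We have
\[
  h^2 1_S\le|f|^2\quad\text{pointwise},\qquad |f|^2\prec|g|^2 ,
\]
and two applications of the Hausdorff--Young inequality then bound
$1_S*1_{-S}$ in terms of $\|g\|_p$. The second application requires $p\ge8/3$.
The outcome is $|S|\lesssim h^{2-2p}\|g\|_p^p$, and tensor powers convert this
into Theorem~\ref{thm:ineq}. The idea of studying the additive structure of a
large value set comes from the theory of Dirichlet polynomials, in particular
from Heath-Brown~\cite{HB} and Guth and Maynard~\cite{GM}.

We carry out the argument for matrices, since that case contains the others.
The function $1_S$ becomes a spectral projection, convolution becomes the
entrywise product, and a choice of weights makes up for the lack of translation
invariance. This occupies Sections~\ref{sec:large}--\ref{sec:upper}.

For the lower bound we start from the cone $\{(t,tu,tu^2)\}$ modulo a prime
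$q$, with the Legendre symbol of $t$ as the sign. This cone, and the use of
quadratic residues to obstruct extension estimates on it, go back to
Mockenhaupt and Tao~\cite{MT}. In Section~\ref{sec:cone} we compress its last
coordinate to about $q^{p-2}$ values by random rounding. This leaves a set of
about $q^2$ integers of size $O(q^p)$ with majorant constant
$\gtrsim q^{1/2-1/p}$.

Implicit constants depend only on the exponents, and $\ell'$ denotes the
exponent conjugate to $\ell$.

\section{From large singular values to an entrywise square}\label{sec:large}

In this section and the next, $2<p\le3$, the matrix $F$ is Hermitian, and $G$
is real symmetric with no zero row. We assume
\[
  F\prec G,\qquad\|G\|\le1,
\]
and we set
\[
  Y:=(G^2)^{p/2},\qquad X:=\tr Y=\|G\|_{S_p}^p .
\]
Inequalities between Hermitian matrices refer to the positive semidefinite
order.

Fix $h>0$, and let $P$ be the spectral projection of $F$ for the interval
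$(h,\infty)$. We want to bound $K:=\tr P$, and may assume $K\ge1$. Introduce
the weights
\begin{equation}\label{eq:weights}
  w_i:=Y_{ii}+\frac XK P_{ii},\qquad\text{so that}\qquad\sum_iw_i=2X .
\end{equation}
They are positive, since $Y_{ii}=0$ would force the $i$-th row of $G$ to
vanish. Define real symmetric matrices $\Phi$ and $\Psi$ by
\[
  \Phi_{ij}:=\frac{|P_{ij}|^2}{\sqrt{w_iw_j}},\qquad
  \Psi_{ij}:=\frac{|(F^2)_{ij}|^2}{\sqrt{w_iw_j}} .
\]

\begin{lemma}\label{lem:order}
We have $0\le h^4\Phi\le\Psi$ and $\tr\Phi\le K^2/X$.
\end{lemma}

\begin{proof}
Let $\circ$ denote the entrywise product, and a bar the entrywise complex
conjugate. Both operations preserve positive semidefiniteness, the first by
Schur's product theorem. Since $0\le h^2P\le F^2$, we have
$P\circ\overline P\ge0$ and
\[
  F^2\circ\overline{F^2}-h^4P\circ\overline P
  =(F^2-h^2P)\circ\overline{F^2}+h^2P\circ\overline{(F^2-h^2P)}\ge0 .
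\]
Multiplying on both sides by the diagonal matrix with entries $w_i^{-1/2}$
gives the first assertion. For the second, $w_i\ge XP_{ii}/K$ gives
\[
  \tr\Phi=\sum_i\frac{P_{ii}^2}{w_i}\le\frac KX\sum_iP_{ii}=\frac{K^2}X .
  \qedhere
\]
\end{proof}

The next statement is the form of the Hal\'asz--Montgomery inequality that we
need.

\begin{proposition}\label{prop:HM}
For $1<\ell\le p$,
\begin{equation}\label{eq:HM}
  K^2\le(4/h^2)^{p/\ell}\,X^{1+1/\ell}\,\|\Phi\|_{S_{\ell'}} .
\end{equation}
\end{proposition}

\begin{proof}
By the definition of $P$ and the hypothesis $F\prec G$,
\[
  Kh\le\tr(FP)\le\sum_{i,j}G_{ij}|P_{ij}| .
\]
The Cauchy--Schwarz inequality, together with $\|G\|\le1$
and~\eqref{eq:weights}, yields
\[
  K^2h^2\le\Big(\sum_{i,j}G_{ij}\sqrt{w_iw_j}\Big)
  \Big(\sum_{i,j}G_{ij}\Phi_{ij}\Big)\le2X\tr(G\Phi).
\]
Put $\lambda=h^2/4$. Let $G_\lambda$ be obtained from $G$ by keeping the
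eigenvalues greater than $\lambda$ and replacing the others by zero. Then
$G\le\lambda I+G_\lambda$, and $\ell\le p$ implies
\[
  \|G_\lambda\|_{S_\ell}^\ell\le\lambda^{\ell-p}X .
\]
Since $\Phi\ge0$, H\"older's inequality for Schatten norms and
Lemma~\ref{lem:order} give
\[
  K^2h^2\le2X\lambda\tr\Phi+2X\tr(G_\lambda\Phi)
  \le\tfrac12K^2h^2+2X^{1+1/\ell}\lambda^{1-p/\ell}\|\Phi\|_{S_{\ell'}} .
\]
Absorbing the first term and dividing by $h^2/2=2\lambda$
proves~\eqref{eq:HM}.
\end{proof}

\section{Bounds for the entrywise square}\label{sec:square}

By Proposition~\ref{prop:HM}, it remains to bound a Schatten norm of $\Phi$. Set
\[
  m:=\frac p{2p-4},\qquad m'=\frac p{4-p},\qquad
  k_{ij}:=\frac{|(F^2)_{ij}|^2}{w_iw_j} .
\]
Thus $\Psi_{ij}=\sqrt{w_iw_j}\,k_{ij}$. Note that $m\ge3/2$, and that $m\le2$
exactly when $p\ge8/3$.

We use complex interpolation in the following form; see
\cite[Theorem~2.9]{Trace} for the Schatten case. Let $\|\cdot\|_{(s)}$ denote
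either the $L^s$ norms for a measure on a finite set, or the $S_s$ norms on
matrices of a fixed size. Let $T_z$ be bounded and analytic on the strip
$1/2\le\Re z\le1$. If $\|T_z\|_{(2)}\le C$ for $\Re z=1/2$ and
$\|T_z\|_{(\infty)}\le1$ for $\Re z=1$, then
\begin{equation}\label{eq:interp}
  \|T_\theta\|_{(1/(1-\theta))}\le C^{2(1-\theta)},\qquad 1/2\le\theta<1 .
\end{equation}
Below, $0^z$ is interpreted as $0$.

\subsection{The rows}

\begin{lemma}\label{lem:rows}
For every $i$,
\[
  \sum_jk_{ij}^m\,w_j\le1 .
\]
\end{lemma}

\begin{proof}
Fix $i$, give the point $j$ the mass $w_j$, and consider the functions
\[
  T_z(j):=\frac{(Y^z)_{ij}}{\sqrt{w_iw_j}} .
\]
If $\Re z=1$, then $Y^z=Y^{1/2}UY^{1/2}$ with $\|U\|\le1$. Hence
$|(Y^z)_{ij}|\le\sqrt{Y_{ii}Y_{jj}}$, and so $|T_z(j)|\le1$. If $\Re z=1/2$,
then $Y^z(Y^z)^*=Y$, and so
\[
  \sum_j|T_z(j)|^2w_j=\frac{Y_{ii}}{w_i}\le1 .
\]
Apply~\eqref{eq:interp} with $\theta=2/p$. Since $Y^\theta=G^2$ and
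$1/(1-\theta)=2m$, we obtain
\[
  \sum_j\left(\frac{(G^2)_{ij}^2}{w_iw_j}\right)^{m}w_j\le1 .
\]
Finally, $F\prec G$ implies $|(F^2)_{ij}|\le(G^2)_{ij}$.
\end{proof}

\subsection{The range $8/3\le p\le3$}

Here Lemma~\ref{lem:rows} controls a Schatten norm directly. The argument is a
weighted form of Russo's Hausdorff--Young theorem for integral
operators~\cite{Russo}.

\begin{proposition}\label{prop:high}
If $8/3\le p\le3$, then
\[
  \|\Phi\|_{S_{m'}}\le h^{-4}(2X)^{1/m'} .
\]
\end{proposition}

\begin{proof}
Let $T_z$ be the symmetric matrix with entries $\sqrt{w_iw_j}\,k_{ij}^{mz}$.
For $\Re z=1$, Lemma~\ref{lem:rows} gives
\[
  \sum_j|(T_z)_{ij}|\sqrt{w_j}\le\sqrt{w_i}
\]
for every $i$, so $\|T_z\|\le1$ by Schur's test. For $\Re z=1/2$, the same
lemma gives
\[
  \|T_z\|_{S_2}^2=\sum_iw_i\sum_jk_{ij}^mw_j\le2X .
\]
Since $1<m\le2$, we may take $\theta=1/m$ in~\eqref{eq:interp}. Then
$T_\theta=\Psi$, and so $\|\Psi\|_{S_{m'}}\le(2X)^{1/m'}$. Schatten norms are
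monotone on positive semidefinite matrices, so the claim follows from
Lemma~\ref{lem:order}.
\end{proof}

\subsection{The range $2<p<8/3$}

When $m>2$ we estimate the Hilbert--Schmidt norm instead.

\begin{proposition}\label{prop:low}
If $2<p<8/3$, then
\[
  \|\Phi\|_{S_2}^{2/m'}\le h^{-4}K^{1-2/m}(2X)^{1/m} .
\]
\end{proposition}

\begin{proof}
In this proof $L^s$ refers to the measure that gives the pair $(i,j)$ the mass
$w_iw_j$. Put $\pi_{ij}=|P_{ij}|^2/(w_iw_j)$. Then
\[
  \|\pi\|_{L^1}=\tr P^2=K,\qquad\|\pi\|_{L^2}=\|\Phi\|_{S_2},\qquad
  \|k\|_{L^m}^m\le2X,
\]
the last by Lemma~\ref{lem:rows}. Lemma~\ref{lem:order} and H\"older's
inequality give
\[
  h^4\|\Phi\|_{S_2}^2\le\tr(\Phi\Psi)=\sum_{i,j}\pi_{ij}k_{ij}w_iw_j
  \le\|\pi\|_{L^{m'}}(2X)^{1/m} .
\]
Since $1<m'<2$, another application of H\"older's inequality gives
\[
  \|\pi\|_{L^{m'}}\le\|\pi\|_{L^1}^{1-2/m}\|\pi\|_{L^2}^{2/m}
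  =K^{1-2/m}\|\Phi\|_{S_2}^{2/m} .
\]
Combine the two estimates and use $2-2/m=2/m'$.
\end{proof}

\section{The upper bounds}\label{sec:upper}

Throughout this section $2<p\le3$ and
\begin{equation}\label{eq:r}
  r:=\begin{cases}
    2p-2,&8/3\le p\le3,\\[0.5ex]
    \dfrac{2p(6-p)}{8-p},&2<p<8/3 .
  \end{cases}
\end{equation}
In both cases $r>p$.

\subsection{The majorant inequality}

\begin{proposition}\label{prop:matrix}
For all matrices $F\prec G$,
\begin{equation}\label{eq:matrix}
  \|F\|_{S_r}^r\le\|G\|^{r-p}\|G\|_{S_p}^p .
\end{equation}
\end{proposition}

\begin{proof}
We first show that, in the setting of Section~\ref{sec:large},
\begin{equation}\label{eq:weak0}
  K\lesssim h^{-r}X .
\end{equation}
Suppose $p\ge8/3$. Take $\ell=m$ in~\eqref{eq:HM}, which is allowed because
$1<m\le2<p$. Since $p/m=2p-4$, Proposition~\ref{prop:high} gives
\[
  K^2\lesssim h^{-(4p-8)}X^{1+1/m}\cdot h^{-4}X^{1/m'}=h^{-(4p-4)}X^2 ,
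\]
which is~\eqref{eq:weak0}.

Suppose $p<8/3$. Take $\ell=2$ in~\eqref{eq:HM}, and write $K=\kappa X$. Since
$(1-2/m)m'/2=1-m'/2$, Proposition~\ref{prop:low} reads
\[
  \|\Phi\|_{S_2}\lesssim h^{-2m'}\kappa^{1-m'/2}X^{1/2} .
\]
Hence $\kappa^2X^2\lesssim h^{-p-2m'}\kappa^{1-m'/2}X^2$, that is,
$\kappa^{1+m'/2}\lesssim h^{-p-2m'}$. This is~\eqref{eq:weak0}, because
\[
  \frac{p+2m'}{1+m'/2}=\frac{2p(6-p)}{8-p} .
\]

Now let $F\prec G$ be arbitrary. By homogeneity we may assume $\|G\|=1$. Apply
\eqref{eq:weak0} to the Hermitian matrices
\[
  \begin{pmatrix}0&F\\F^*&0\end{pmatrix}\prec
  \begin{pmatrix}0&G\\G^*&0\end{pmatrix},
\]
after deleting from both the indices at which the second has a zero row. The
positive eigenvalues of the first are the nonzero singular values of $F$, with
multiplicity. Thus there is a constant $C$, depending only on $p$, such that
\begin{equation}\label{eq:weak}
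  \#\{\text{singular values of $F$ exceeding }h\}\le Ch^{-r}\|G\|_{S_p}^p,
  \qquad h>0 .
\end{equation}

Finally, apply~\eqref{eq:weak} to $F^{\otimes n}\prec G^{\otimes n}$, noting
that $\|G^{\otimes n}\|=1$. Letting $h$ increase to a nonzero singular value of
$F^{\otimes n}$, we see that this value, counted with its multiplicity,
contributes at most $C\|G\|_{S_p}^{pn}$ to $\|F^{\otimes n}\|_{S_r}^r$. There
are at most $(n+1)^{\operatorname{rank}F}$ distinct such values. Therefore
\[
  \|F\|_{S_r}^{rn}\le C(n+1)^{\operatorname{rank}F}\|G\|_{S_p}^{pn} .
\]
Taking $n$-th roots and letting $n\to\infty$ proves~\eqref{eq:matrix}.
\end{proof}

\begin{proposition}\label{prop:groups}
If $f\prec g$, then
\begin{equation}\label{eq:poly}
  \|f\|_r^r\le g(0)^{r-p}\|g\|_p^p .
\end{equation}
If $\mu$ is a finite positive measure on $\R^d$ and $a$ is measurable with
$|a|\le1$, then
\begin{equation}\label{eq:meas}
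  \int_{\R^d}|\widehat{a\mu}|^r\le\mu(\R^d)^{r-p}\int_{\R^d}|\widehat\mu|^p .
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha,\beta$ be functions on a finite abelian group with
$|\alpha|\le\beta$. The matrices $(\alpha(\xi-\eta))$ and $(\beta(\xi-\eta))$
are diagonalized by the characters. Their singular values are the moduli of the
unnormalized Fourier transforms, and the second has operator norm $\sum\beta$.
So~\eqref{eq:matrix} gives
\begin{equation}\label{eq:finite}
  \sum_x|\widehat\alpha(x)|^r\le\Big(\sum_\xi\beta(\xi)\Big)^{r-p}
  \sum_x|\widehat\beta(x)|^p .
\end{equation}
For large $L$, regard the coefficients of $f$ and $g$ as functions on
$\Z/L\Z$. Divide~\eqref{eq:finite} by $L$ and let $L\to\infty$ to
obtain~\eqref{eq:poly}.

Next let $\alpha,\beta$ be Schwartz functions on $\R^d$ with
$|\alpha|\le\beta$. On $(\Z/L^2\Z)^d$ define
\[
  \alpha_L(\xi):=L^{-d}\sum_{n\equiv\xi\ (\mathrm{mod}\ L^2)}\alpha(n/L),
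\]
and define $\beta_L$ in the same way. By Poisson summation,
$\widehat{\alpha_L}(x)=\sum_{n\in\Z^d}\widehat\alpha(x/L+Ln)$. For
$x\in[-L^2/2,L^2/2)^d$, the terms with $n\ne0$ add up to less than any power of
$1/L$. Dividing~\eqref{eq:finite} by $L^d$ and letting $L\to\infty$ therefore
gives
\[
  \int|\widehat\alpha|^r\le\Big(\int\beta\Big)^{r-p}\int|\widehat\beta|^p .
\]
Apply this to
$\alpha=(\widehat{\phi_\varepsilon}\,a\mu)*\phi_\varepsilon$ and
$\beta=(\widehat{\phi_\varepsilon}\,\mu)*\phi_\varepsilon$, where
$\phi_\varepsilon(\xi)=\varepsilon^{-d}e^{-\pi|\xi|^2/\varepsilon^2}$. We have
$\int\beta\le\mu(\R^d)$, and
$\widehat\beta=(\widehat\mu*\phi_\varepsilon)\widehat{\phi_\varepsilon}$ has
$L^p$ norm at most that of $\widehat\mu$. Also
$\widehat\alpha\to\widehat{a\mu}$ pointwise as $\varepsilon\to0$. Fatou's lemma
gives~\eqref{eq:meas}.
\end{proof}

\subsection{The majorant constants}

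We now interpolate between the exponents $2$ and $r$. Put
\[
  \gamma:=\frac{(p-2)(r-p)}{p^2(r-2)} .
\]
Substituting~\eqref{eq:r} gives
\begin{equation}\label{eq:gamma}
  \gamma=\frac{p-2}{2p^2}\quad(8/3\le p\le3),\qquad
  \gamma=\frac{(p-2)(4-p)}{2p(7p-p^2-8)}\quad(2<p<8/3).
\end{equation}

\begin{proposition}\label{prop:upper}
For $2<p\le3$,
\[
  M_p(N)\le N^\gamma,\qquad B_p(N)\lesssim N^\gamma,\qquad
  B_p(\Lambda)\le|\Lambda|^{p\gamma/2} .
\]
\end{proposition}

\begin{proof}
Let $\theta=(p-2)/(r-2)$, so that $p=2(1-\theta)+r\theta$. For $N\times N$
matrices $F\prec G$ we have
\[
  \|F\|_{S_2}\le\|G\|_{S_2}\le N^{1/2-1/p}\|G\|_{S_p},\qquad
  \|F\|_{S_r}\le\|G\|_{S_p},
\]
the second by~\eqref{eq:matrix} and $\|G\|\le\|G\|_{S_p}$. By H\"older's
inequality,
\[
  \|F\|_{S_p}^p\le\|F\|_{S_2}^{2(1-\theta)}\|F\|_{S_r}^{r\theta}
  \le N^{(1-2/p)(1-\theta)}\|G\|_{S_p}^p=N^{p\gamma}\|G\|_{S_p}^p .
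\]

For polynomials $f\prec g\ne0$, use $\|f\|_2\le\|g\|_2\le\|g\|_p$
and~\eqref{eq:poly} in the same way. This gives
\[
  \|f\|_p\le\left(\frac{g(0)}{\|g\|_p}\right)^{p\gamma}\|g\|_p .
\]
If the frequencies of $g$ lie in $\{1,\dots,N\}$, then $\Re g(x)\ge g(0)/2$ for
$|x|\le1/(6N)$, and so $g(0)\le2(3N)^{1/p}\|g\|_p$. If $g=g_\Lambda$, then also
$g(0)=|\Lambda|^{1/2}\|g\|_2\le|\Lambda|^{1/2}\|g\|_p$. These two bounds give
the remaining assertions.
\end{proof}

\section{The compressed cone}\label{sec:cone}

In this section $2<p\le3$, the prime $q$ is large, and $\chi$ is the Legendre
symbol modulo $q$. We use the Marcinkiewicz--Zygmund inequality
\cite[Vol.~II, Chapter~X, Theorem~7.5]{Zyg}: if $L$ is odd and the frequencies
of a trigonometric polynomial $\varphi$ lie among $L$ consecutive integers, then
\begin{equation}\label{eq:MZ}
  \int_\T|\varphi|^p\asymp\frac1L\sum_{j=0}^{L-1}|\varphi(j/L)|^p .
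\end{equation}

\subsection{The sums over the cone}

For $x\in\T$ and $y,z\in\Z$, define
\begin{align*}
  \mathcal G(x,y,z)&:=\sum_{t=1}^{q-1}\ \sum_{u\bmod q}
    e\Big(tx+\frac{t(yu+zu^2)}q\Big),\\
  \mathcal F(x,y,z)&:=\sum_{t=1}^{q-1}\ \sum_{u\bmod q}\chi(t)\,
    e\Big(tx+\frac{t(yu+zu^2)}q\Big).
\end{align*}

\begin{lemma}\label{lem:cone}
If $q\nmid z$, then for every $y$,
\[
  \int_\T|\mathcal G(x,y,z)|^p\,dx\lesssim q^p,\qquad
  \int_\T|\mathcal F(x,y,z)|^p\,dx\asymp q^{3p/2-1} .
\]
Moreover, $\mathcal G(x,y,0)=0$ if $q\nmid y$, and
$\int_\T|\mathcal G(x,0,0)|^p\,dx\asymp q^{2p-1}$.
\end{lemma}

\begin{proof}
Put
\[
  \Delta(x):=\sum_{t=1}^{q-1}e(tx),\qquad
  \Theta(x):=\sum_{t=1}^{q-1}\chi(t)e(tx).
\]
We have $\Delta(0)=q-1$ and $\Delta(j/q)=-1$ for $q\nmid j$, while each
$\Theta(j/q)$ is zero or a Gauss sum of modulus $\sqrt q$. By~\eqref{eq:MZ}
with $L=q$,
\[
  \|\Delta\|_p^p\asymp q^{p-1},\qquad\|\Theta\|_p^p\lesssim q^{p/2} .
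\]
Let $q\nmid z$, and choose an integer $c$ with $4zc\equiv y^2\pmod q$.
Completing the square gives
\[
  \sum_{u\bmod q}e\Big(\frac{t(yu+zu^2)}q\Big)=\tau\,\chi(tz)\,e(-tc/q),
  \qquad\tau:=\sum_{u\bmod q}e(u^2/q),\quad|\tau|=\sqrt q .
\]
The factor $\chi(t)$ produced here survives in $\mathcal G$ and is cancelled in
$\mathcal F$. Thus
\[
  |\mathcal G(x,y,z)|=\sqrt q\,|\Theta(x-c/q)|,\qquad
  |\mathcal F(x,y,z)|=\sqrt q\,|\Delta(x-c/q)| ,
\]
which proves the first two estimates. For $z=0$, the sum over $u$ vanishes
unless $q\mid y$, and $\mathcal G(x,0,0)=q\Delta(x)$.
\end{proof}

\subsection{Random rounding}

The large value of $\mathcal G$ at $y=z=0$ is harmless once $z$ ranges over
about $q^{p-2}$ values. We therefore keep only that many.

\begin{proposition}\label{prop:example}
There are an odd integer $L$ with $q^p\le L\le64q^p$, a set
$\Lambda\subset\{1,\dots,L\}$ with $|\Lambda|=q(q-1)$, and a polynomial
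$f=\sum_{n\in\Lambda}\pm e(nx)$, such that
\[
  \|g_\Lambda\|_p\lesssim q,\qquad\|f\|_p\gtrsim q^{3/2-1/p} .
\]
\end{proposition}

\begin{proof}
Put $J=\lceil q^{p-2}\rceil$, so that $2\le J\le q$. By Bertrand's postulate
there is a prime $q_1$ with $q<q_1<2q$, and there are at least three primes
between $2J$ and $16J$. Let $q_2$ be one of these that differs from $q$ and
$q_1$. Set $L=qq_1q_2$. Then $L$ is odd and $q^p\le L\le64q^p$.

Let $W(z)=\max(1-|z|/J,0)$, and let $\mathcal K(x)=\sum_{z\in\Z}W(z)e(zx)\ge0$
be the Fej\'er kernel. Independently for each pair $(t,u)$, with $1\le t\le q-1$
and $u$ modulo $q$, choose a random residue $\rho_{t,u}$ modulo $q_2$ with
\[
  \mathbb P(\rho_{t,u}=\rho)=\frac1{q_2}\,
  \mathcal K\Big(\frac{tu^2}q-\frac\rho{q_2}\Big).
\]
Since $J<q_2/2$, orthogonality of the characters modulo $q_2$ shows that these
numbers add up to $1$, and that
\begin{equation}\label{eq:round}
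  \E\,e(z\rho_{t,u}/q_2)=W(z)\,e(ztu^2/q)\qquad(z\in\Z,\ |z|<q_2/2).
\end{equation}
Define $n_{t,u}\in\{1,\dots,L\}$ by
\[
  n_{t,u}\equiv t\pmod{q_1},\qquad n_{t,u}\equiv tu\pmod q,\qquad
  n_{t,u}\equiv\rho_{t,u}\pmod{q_2}.
\]
The first two congruences determine $(t,u)$, so these integers are distinct.
Let $\Lambda$ be the set of them, and put
\[
  g(\omega):=\sum_{t,u}e(n_{t,u}\omega)=g_\Lambda(\omega),\qquad
  f(\omega):=\sum_{t,u}\chi(t)e(n_{t,u}\omega).
\]

Write $\|\cdot\|_*$ for the normalized $\ell^p$ norm on the $L$ points
$j/L\in\T$. Each of these points has a unique representation
\[
  \omega=\frac x{q_1}+\frac yq+\frac z{q_2},\qquad
  0\le x<q_1,\quad0\le y<q,\quad|z|<q_2/2,
\]
with integers $x,y,z$. By~\eqref{eq:round},
\[
  \E g(\omega)=W(z)\,\mathcal G(x/q_1,y,z),\qquad
  \E f(\omega)=W(z)\,\mathcal F(x/q_1,y,z).
\]
For fixed $y$ and $z$, inequality~\eqref{eq:MZ} with $q_1$ nodes compares the
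average over $x$ with the integral in Lemma~\ref{lem:cone}. If $W(z)\ne0$ and
$z\ne0$, then $q\nmid z$, because $J\le q$. Separating the term $z=0$, we get
\[
  \|\E g\|_*^p\lesssim q^p+\frac{q^{2p-1}}{qq_2}\lesssim q^p .
\]
The integers $z$ with $1\le|z|\le J/2$ make up at least $1/32$ of all residues
modulo $q_2$, and they satisfy $W(z)\ge1/2$. Hence
\[
  \|\E f\|_*^p\gtrsim q^{3p/2-1} .
\]

At each point, $g-\E g$ and $f-\E f$ are sums of fewer than $q^2$ independent
centered variables of modulus at most $2$. Their fourth moments are therefore
$O(q^4)$. Since $p\le4$,
\[
  \E\big(\|g-\E g\|_*^p+\|f-\E f\|_*^p\big)\lesssim q^p .
\]
Fix an outcome for which the quantity in parentheses is $O(q^p)$. Then
$\|g\|_*\lesssim q$. Since $3/2-1/p>1$ and $q$ is large, we also have
$\|f\|_*\gtrsim q^{3/2-1/p}$. A last application of~\eqref{eq:MZ}, now with $L$
nodes, replaces $\|\cdot\|_*$ by $\|\cdot\|_p$.
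\end{proof}

Since $\|f\|_2\le q$, log-convexity of the norms extends the lower bound to
larger exponents:
\begin{equation}\label{eq:larger}
  \|f\|_s\gtrsim q^{3/2-1/s}\qquad(p\le s<\infty).
\end{equation}
Indeed, $\|f\|_p/q\le(\|f\|_s/q)^\vartheta$ with
$\vartheta=(1/2-1/p)/(1/2-1/s)$.

\section{The two bounds meet}\label{sec:meet}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
The two inequalities are~\eqref{eq:poly} and~\eqref{eq:matrix}. Let
$p\le r<2p-2$, and take $f$ and $g=g_\Lambda$ from
Proposition~\ref{prop:example}. Since $g(0)\le q^2$,
inequality~\eqref{eq:larger} gives
\[
  \frac{\|f\|_r^r}{g(0)^{r-p}\|g\|_p^p}\gtrsim
  \frac{q^{3r/2-1}}{q^{2r-p}}=q^{p-1-r/2},
\]
which tends to infinity with $q$. So no polynomial inequality holds with
exponent $r$. A matrix inequality would imply a polynomial one with the same
constant, by the first paragraph of the proof of Proposition~\ref{prop:groups}.
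\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
The first assertion is~\eqref{eq:meas}. For the second it is enough to treat
$d=1$, since we may take the product with a smooth compactly supported density
in the other variables. As $\widehat{a\mu}$ is bounded, it is also enough to
treat $p\le r<2p-2$.

Let $\phi$ be a smooth probability density supported in $[-1/4,1/4]$. Then
$\widehat\phi$ decays rapidly, and $|\widehat\phi|\ge1/\sqrt2$ on $[-1/2,1/2]$.
With $L$, $\Lambda$ and $f=\sum_{n\in\Lambda}\varepsilon_ne(nx)$ as in
Proposition~\ref{prop:example}, define
\[
  d\mu_q:=\frac L{|\Lambda|}\sum_{n\in\Lambda}\phi(L\xi-n)\,d\xi,\qquad
  d\nu_q:=\frac L{|\Lambda|}\sum_{n\in\Lambda}\varepsilon_n\phi(L\xi-n)\,d\xi .
\]
Then $\mu_q$ is a probability measure on $[0,2]$, and $|\nu_q|\le\mu_q$. We have
\[
  \widehat{\mu_q}(x)=|\Lambda|^{-1}g_\Lambda(-x/L)\,\widehat\phi(x/L),
\]
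and the same formula holds for $\nu_q$ with $f$ in place of $g_\Lambda$. Hence
\[
  \int_\R|\widehat{\mu_q}|^p\lesssim Lq^{-2p}q^p\lesssim1,\qquad
  \int_\R|\widehat{\nu_q}|^r\gtrsim Lq^{-2r}q^{3r/2-1}\ge q^{p-1-r/2} .
\]
Choose large primes $q(j)\ge2^{j^2}$, and put
$\mu=\sum_{j\ge1}2^{-j}\mu_{q(j)}$. Then $\widehat\mu\in L^p(\R)$. Each measure
$2^{-j}\nu_{q(j)}$ has the form $a_j\mu$ with $|a_j|\le1$, and
$\|\widehat{a_j\mu}\|_{L^r(\R)}\to\infty$. By the closed graph theorem, the map
$a\mapsto\widehat{a\mu}$ does not send $L^\infty(\mu)$ into $L^r(\R)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:below}]
The upper bounds follow from Proposition~\ref{prop:upper}
and~\eqref{eq:gamma}. For the lower bounds we may assume that $N$ is large,
since both constants are at least $1$. Choose a prime $q\asymp N^{1/p}$ with
$64q^p\le N$. Proposition~\ref{prop:example} gives
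\[
  B_p(N)\ge\frac{\|f\|_p}{\|g_\Lambda\|_p}\gtrsim q^{1/2-1/p}
  \asymp N^{(p-2)/(2p^2)} .
\]
Let $F\prec G$ be the $L\times L$ circulant matrices formed from the
coefficients of $f$ and $g_\Lambda$, padded with zeros to size $N\times N$. Up
to zeros, their singular values are $|f(j/L)|$ and $|g_\Lambda(j/L)|$ for
$0\le j<L$. By~\eqref{eq:MZ},
\[
  M_p(N)\ge\frac{\|F\|_{S_p}}{\|G\|_{S_p}}
  \asymp\frac{\|f\|_p}{\|g_\Lambda\|_p}\gtrsim N^{(p-2)/(2p^2)} .\qedhere
\]
\end{proof}

The same estimates settle the problem in terms of the number of frequencies.
For $8/3\le p\le3$, Proposition~\ref{prop:upper} gives
\[
  B_p(\Lambda)\le|\Lambda|^{(p-2)/(4p)}
\]
for every finite $\Lambda\subset\Z$, and the sets of
Proposition~\ref{prop:example} attain this bound up to a constant factor.

\appendix
\section{AI usage}
The arguments and the text of this paper were produced by an AI system. No step
depends on machine computation, and no formal verification is claimed.

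\end{document}
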